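\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\kv}{{\bf k}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cN}{{\cal N}}
\newcommand{\tr}{{\rm tr}\,}
\begin{document}

\begin{center}
{\bf THE LARGE $N$ LIMIT OF THE GENERALIZED KPZ EQUATION}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that mode coupling is the $N\to\infty$ limit of the O(3) KPZ
equation with $N=2j+1$ components, to all orders in the coupling in any
dimension and non-perturbatively for $d=1$. The first statement follows from a
proof of the Amit-Roginsky conjecture. The tetrahedron has weight of order
$N^{-1/2}$, one further skeleton is $O(N^{-2/3})$, and all other vertex
corrections obey a single sharp bound of order $N^{-1}\ln N$. For $d=1$ the
correlation function converges at any coupling strength, uniformly in the
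system size and the cutoff. We derive $z=3/2$ for the limit without assuming
scaling.
\end{abstract}

The roughening of a growing surface is commonly modelled by the equation of
Kardar, Parisi and Zhang (KPZ) \cite{KPZ},
\begin{equation}
\partial_t\phi=\nu\nabla^2\phi+\lambda(\nabla\phi)^2+\eta ,
\end{equation}
in which $\phi$ is the height above a $d$ dimensional substrate and $\eta$ is
Gaussian white noise of strength $2D$. Height differences over a distance $r$
are expected to be of size $r^\chi$ and to relax in a time $r^z$.

One of the few analytic routes to these exponents at strong coupling is to
discard all vertex corrections. The correlation function $C$ and the response
function $G$ then obey the mode coupling (MC) equations \cite{BKS,cates},
\begin{align}
C(\kv,\omega)&=|G(\kv,\omega)|^2\Bigl[2D+2\lambda^2\!\int
(\kv_+\!\cdot\kv_-)^2\,C(\kv_+,\omega_+)\,C(\kv_-,\omega_-)\Bigr],\nonumber\\
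G^{-1}(\kv,\omega)&=\nu k^2-i\omega+4\lambda^2\!\int
(\kv_+\!\cdot\kv_-)(\kv_+\!\cdot\kv)\,C(\kv_+,\omega_+)\,G(\kv_-,\omega_-).
\label{MC}
\end{align}
Here $\kv_++\kv_-=\kv$, $\omega_++\omega_-=\omega$, and the measure is
$d^dk_+d\omega_+/(2\pi)^{d+1}$. An approximate solution by Doherty, Moore, Kim
and Bray \cite{DMKB} reached $z=2$ at $d\approx3.6$. Later studies moved this
dimension to $4$ \cite{colaiori} and found a second branch of solutions
\cite{canet}.

The usual justification of Eq.~(\ref{MC}) is that it becomes exact for a field
with many components. Kraichnan introduced such models with random couplings
\cite{kraichnan}, and a limit of this kind has been proved for spherical spin
glasses \cite{BDG}. Doherty et al., like Mou and Weichman for turbulence
\cite{mou}, used the non-random O(3) couplings of Amit and Roginsky
\cite{amit}. Their argument has two gaps. First, Amit and Roginsky checked that
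vertex corrections are small only for special families of graphs and,
numerically, at low orders. Benedetti and Delporte stressed that a general
proof is lacking \cite{BD}, as did Biggs, Lin and Maldacena, who recently gave
a heuristic explanation \cite{BLM}. The identification of the leading
corrections was likewise left open in Ref.~\cite{DMKB}. Second, an estimate of
each graph does not control their sum at strong coupling. We shall close the
first gap in every dimension and the second for $d=1$.

Let $j\ge2$ be even and let $V$ be the real space of spherical harmonics of
degree $j$, of dimension $N=2j+1$. Up to sign there is one rotationally
invariant tensor on $V$ with
\begin{equation}
\sum_{b,c}T_{abc}T_{a'bc}=\delta_{aa'} .
\label{orth}
\end{equation}
It is the Clebsch-Gordan coefficient in a real orthonormal basis, and it is
totally symmetric. The generalized KPZ equation is \cite{norm}
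\begin{equation}
\partial_t\phi_a=\nu\nabla^2\phi_a+\lambda\sum_{b,c}T_{abc}\,
\nabla\phi_b\cdot\nabla\phi_c+\eta_a ,
\label{model}
\end{equation}
with independent noises $\eta_a$. We take $N$ to be large. The symbols
$\lesssim$ and $\asymp$ denote one-sided and two-sided bounds with absolute
constants.

We consider first the graphs for $C$ and $G$. Each is a graph of the scalar
theory multiplied by a contraction of $T$'s, which by Schur's lemma has the
form $A(\Gamma)\delta_{ab}$. Here $\Gamma$ is the connected cubic graph made by
joining the two external lines, and $NA(\Gamma)$ is its complete contraction.
The weight $A(\Gamma)$ vanishes if $\Gamma$ has a bridge (a line whose removal
disconnects it), because $V$ contains no invariant vector. By Eq.~(\ref{orth})
the weight is unchanged when a bubble, that is two vertices joined by two
lines, is replaced by a single line.

Remove bubbles from a bridgeless graph for as long as possible. We end either
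with two vertices joined by three lines, in which case $A=1$ and the graph is
called melonic, or with a graph having no multiple lines. Our first result is
that in the latter case
\begin{equation}
\begin{array}{ll}
A=\kappa=O(N^{-1/2}) & \mbox{for the tetrahedron,}\\[2pt]
A=\kappa'=O(N^{-2/3}) & \mbox{for the complete bipartite graph }K_{3,3},\\[2pt]
|A|\le\epsilon^2\asymp N^{-1}\ln N & \mbox{for every other graph.}
\end{array}
\label{main1}
\end{equation}
The number $\epsilon$ does not depend on the graph or on its size, and the last
bound is attained by the cube. The first bound is also sharp. We shall see that
$\kappa$ is $N$ times the $6j$ symbol with all entries equal to $j$, so the
Ponzano-Regge formula, proved by Roberts \cite{roberts}, gives
\begin{equation}
\kappa=\frac{2^{5/4}}{\sqrt{\pi N}}
\Bigl[\cos\Bigl(3N\arccos(-\tfrac13)+\frac{\pi}{4}\Bigr)+o(1)\Bigr].
\end{equation}

The proof reduces an arbitrary graph to rings. Let $T_a$ be the matrix with
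entries $T_{abc}$, and put $X=\sum_aT_a\otimes T_a$. A ring of $n$ vertices,
with one open leg at each, is the tensor $\tr T_{a_1}\cdots T_{a_n}$, and its
squared norm is $\tr X^n$. Standard recoupling \cite{edmonds} shows that on the
spin $l$ part of $V\otimes V$ the eigenvalue of $X$ is $(-1)^ly_l$, where
\begin{equation}
y_l=N\begin{Bmatrix}j&j&j\\ j&j&l\end{Bmatrix},\qquad 0\le l\le 2j,
\qquad y_0=1,\quad y_1=-\tfrac12 .
\end{equation}
The squared norm of the ring is therefore $Np_n$, with
\begin{equation}
p_n=\frac1N\sum_l(2l+1)(-1)^{nl}y_l^n .
\end{equation}
This is the weight of the $n$-sided prism; $p_4$ is that of the cube.

Equation (\ref{orth}) says that the map $Y:V\to V\otimes V$ defined by $T$ is an
isometry. Acting on matrices, $X$ is
$M\mapsto\sum_aT_aMT_a=Y^*(M\otimes1)Y$, so $|y_l|\le1$ and $p_n\le p_4$ for
$n\ge4$. Each $T_c$ has spin $j$, and exchange of the two factors of
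$V\otimes V$ acts on spin $l$ as $(-1)^l$. Hence
\begin{equation}
\kappa=\frac1N\sum_{a,c}\tr(T_aT_c)^2=y_j,\qquad
\kappa'=\frac1N\sum_{a,b,c}\tr(T_aT_bT_c)^2=\frac1N\sum_l(2l+1)y_l^3 .
\end{equation}
By uniqueness of the invariant tensor the ring with $n=3$ equals $\kappa T$, so
$p_3=\kappa^2$. We define
\begin{equation}
\epsilon^2=\max_{n\ge3}p_n=\max(\kappa^2,p_4).
\end{equation}
Attaching a tree to a leg only applies further isometries. Thus {\it a
connected network with open legs and exactly one cycle, of length at least
three, has squared norm at most $N\epsilon^2$.}

Now let $\Gamma$ have $v$ vertices and no bridges or multiple lines. Deleting
the vertices of a shortest cycle, of length $g$, leaves $v-g$ vertices and
$3v/2-2g$ lines, which must contain a cycle if $v\ge2g$. For $g\ge5$ this
condition always holds, since two vertices of the cycle with a common outside
neighbour would give a shorter cycle. For $g=3,4$ it fails only for the
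tetrahedron and $K_{3,3}$. Every other $\Gamma$ thus has two disjoint cycles.
Delete the first, let $Q$ be the component containing the second, and let $P$
consist of all vertices outside $Q$. Both $P$ and $Q$ are connected and contain
a cycle. Cutting the lines between them gives two tensors with
\begin{equation}
NA(\Gamma)=\langle\Psi_P,\Psi_Q\rangle .
\label{cut}
\end{equation}

To bound $\Psi_P$, shrink $Q$ to a point. This point is not a cut vertex, since
$P$ is connected. Nor is any other vertex, since a cut vertex of degree three
implies a bridge. We may therefore use the following theorem \cite{LEC}. The
vertices of a connected graph with no cut vertex can be ordered, with any two
adjacent vertices as first and last, so that all the others have both an
earlier and a later neighbour. Put $Q$ last and build $\Psi_P$ one vertex at a
time, much as Mingo and Speicher do for graphs of matrices \cite{MS}. The first
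vertex is $T$. Each later vertex applies either the isometry $Y$ to one leg or
the contraction $Y^*$ to two legs. Since $P$ has a cycle, $Y^*$ occurs. Just
after its first occurrence the network is connected and has exactly one cycle,
so its squared norm is at most $N\epsilon^2$, and no later step can increase
it. The same holds for $\Psi_Q$. The Schwarz inequality in Eq.~(\ref{cut}) now
gives $|A(\Gamma)|\le\epsilon^2$.

It remains to estimate $\kappa$, $\kappa'$ and $p_4$, for which we need bounds
on $y_l$ that are uniform in $l$. Put $s=l+\frac12$, $s_*=\sqrt3N/2$ and
$r=s_*-s$. The recursion relation for $6j$ symbols \cite{SG} takes the form
\begin{equation}
\Delta_{l+1}-\Delta_l=-q_ly_l,\qquad \Delta_l=\alpha_l(y_l-y_{l-1}),
\label{rec}
\end{equation}
with $\alpha_l=l(N^2-l^2)$, $q_l=4s(s_*^2-s^2-\frac12)$ and
$\Delta_0=\Delta_N=0$. There is a turning point at $r\approx0$. We use the
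discrete WKB method, keeping track of the errors.

Take first $r\ge N^{1/3}$. The ratio of gamma functions
$b(s)=\Gamma(\frac s2+\frac14)/[\sqrt2\,\Gamma(\frac s2+\frac34)]$ satisfies
$b(s+\frac12)b(s-\frac12)=1/s$ and $s\,b(s)^2=1+O(s^{-2})$. Hence
$c_l=Nb(s)b(N-s)b(N+s)\asymp s^{-1/2}$ obeys $\alpha_lc_lc_{l-1}=N^2$, and the
substitution $y_l=c_lv_l$ turns Eq.~(\ref{rec}) into
\begin{equation}
v_{l+1}+v_{l-1}=[2\cos\theta(s)+O(s^{-2})]\,v_l,\qquad
2\cos\theta=\frac{2s^2-N^2}{N^2-s^2}.
\end{equation}
The angle $\theta$ decreases from $2\pi/3$ to $0$, with
$2\pi/3-\theta\asymp(s/N)^2$. It equals $(r/N)^{1/2}$ times a smooth positive
function of $s/N$. Let $E_l=(\sin\theta)^{-1/2}e^{i\Phi}$, where
$\Phi=\int_0^s\theta$. Taylor expansion gives
\begin{equation}
E_{l+1}+E_{l-1}=[2\cos\theta+O(r^{-2})]E_l,\qquad
\sigma_l\equiv{\rm Im}(E_{l+1}\bar E_l)=1+O(r^{-2}).
\end{equation}
In terms of the Wronskian $Z_l=v_lE_{l+1}-v_{l+1}E_l$ we have exactly
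\begin{equation}
v_l={\rm Im}(Z_l\bar E_l)/\sigma_l={\rm Im}(Z_{l-1}\bar E_l)/\sigma_{l-1}.
\label{wkb}
\end{equation}
Subtracting the two recursions and using Eq.~(\ref{wkb}),
\begin{equation}
|Z_l-Z_{l-1}|\lesssim(s^{-2}+r^{-2})|v_lE_l|
\lesssim(s^{-2}+r^{-2})(N/r)^{1/2}\min(|Z_l|,|Z_{l-1}|).
\end{equation}
The coefficients on the right have a bounded sum over $r\ge N^{1/3}$, and
$|Z_0|\asymp1$. So $|Z_l|\asymp1$, the total variation of $Z_l/\sigma_l$ is
bounded, and
\begin{equation}
|y_l|\lesssim s^{-1/2}(N/r)^{1/4}\qquad(r\ge N^{1/3}).
\label{bulk}
\end{equation}

At the end of this range $|y_l|\lesssim N^{-1/3}$. There also
$v_{l+1}-v_l=[v_l(E_{l+1}-E_l)-Z_l]/E_l=O(N^{-1/6})$, so that
$|\Delta_l|\lesssim N^{7/3}$. For $|r|\le N^{1/3}+1$ we have
$\alpha_l\asymp N^3$ and $|q_l|\lesssim N^{7/3}$. By Eq.~(\ref{rec}) the
quantity $N^{1/3}|y_l|+N^{-7/3}|\Delta_l|$ then grows by at most a factor
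$1+O(N^{-1/3})$ per step. It stays bounded up to the first index $l_1$ with
$r\le-N^{1/3}$. For $l\ge l_1$ we have $-q_l\gtrsim N^{7/3}$ and
$\Delta_l=\sum_{m\ge l}q_my_m$. Descending from $l=2j$ shows that these $y_l$
have one sign and decrease in modulus with $l$, and then
$N^{7/3}\sum_{l\ge l_1}|y_l|\lesssim|\Delta_{l_1}|$. Altogether
\begin{equation}
\max_{r<N^{1/3}}|y_l|\lesssim N^{-1/3},\qquad
\sum_{r<N^{1/3}}|y_l|\lesssim1 .
\label{edge}
\end{equation}

Setting $l=j$ in Eq.~(\ref{bulk}) gives $|\kappa|\lesssim N^{-1/2}$. Equations
(\ref{bulk}) and (\ref{edge}) give $Np_4\lesssim1+\sum N/(sr)\lesssim\ln N$.
For $s\le N/2$ we have $|v_l|+|v_{l+1}|\gtrsim|Z_l|\gtrsim1$, which gives
$Np_4\gtrsim\ln N$. Thus $\epsilon^2=p_4\asymp N^{-1}\ln N$ for large $N$.

For $N\kappa'=\sum2sy_l^3$ we need cancellation. The ranges $s\le N^{2/3}$ and
$r<N^{1/3}$ contribute $O(N^{1/3})$ by the bounds just found. Elsewhere
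Eq.~(\ref{wkb}) expresses $sy_l^3$ as a combination of $e^{\pm i\Phi}$ and
$e^{\pm3i\Phi}$. The Kusmin-Landau inequality \cite{GK} states that
$|\sum e^{iF(l)}|\lesssim1/\rho$ over any interval on which $F'$ is monotonic
and at distance at least $\rho$ from $2\pi\mathbb Z$. On a block
$R\le s\le2R$ in the half $s\le s_*/2$, the amplitudes have size and total
variation $O(R^{-1/2})$, and $\rho\gtrsim(R/N)^2$. On a block $R\le r\le2R$ in
the other half the corresponding values are $O(N^{-1/2}(N/R)^{3/4})$ and
$\rho\gtrsim(R/N)^{1/2}$. After summation by parts the blocks contribute
$O(N^2R^{-5/2})$ and $O(N^{3/4}R^{-5/4})$. The sums over dyadic
$R\ge N^{2/3}$ and $R\ge N^{1/3}$ respectively are both $O(N^{1/3})$. This
completes the proof of Eq.~(\ref{main1}).

We can now read off the large $N$ behavior of perturbation theory in any
dimension. Take a periodic box and a momentum cutoff, and omit the zero mode, so
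that each graph is finite. Let $\Sigma$ denote the pair of self-energies in the
Dyson equations for $G$ and $C$. It is a sum of skeleton graphs with full
propagators \cite{MSR}, and these close into graphs $\Gamma$ that cannot be
disconnected by cutting two lines. Beyond one loop such a $\Gamma$ has no
multiple lines. Hence, at each order in $\lambda$,
\begin{equation}
\Sigma=\Sigma_1[C,G]+\kappa\,\Sigma_2[C,G]+\kappa'\,\Sigma_3[C,G]
+O(N^{-1}\ln N).
\label{dyson}
\end{equation}
Here $\Sigma_1$ is the one-loop term in Eq.~(\ref{MC}), $\Sigma_2$ is the sum
of the two-loop skeletons of the scalar theory, and $\Sigma_3$ is the sum of
its three-loop skeletons that close into $K_{3,3}$. The Dyson equations fix the
coefficients of $C$ and $G$ recursively, so each coefficient tends to its MC
value. The leading correction oscillates with $j$ and is of order $N^{-1/2}$,
as low orders had indicated \cite{amit,BD,BLM}, rather than $1/N$ as stated in
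Ref.~\cite{DMKB}. The cube excludes an expansion of the weights in pure powers
of $N$ \cite{cube}. Moreover infinitely many skeletons enter at order $1/N$,
since for even $n\ge6$ Eqs.~(\ref{bulk}) and (\ref{edge}) give
$1\le Np_n\le Np_6\lesssim1$.

We now turn to $d=1$, where perturbation theory can be avoided. For any
$\lambda\ne0$ a change of units sets $\nu=D=\lambda=1$. On a ring of length $L$
we keep the modes $\cK=\{k\in(2\pi/L)\mathbb Z:0<|k|\le\Lambda\}$. We write
$\int_k=L^{-1}\sum_{k\in\cK}$, and functions of momenta are zero when an
argument is outside $\cK$. The slope $u=\partial_x\phi$ obeys
\begin{equation}
\partial_tu_a(k)=-k^2u_a(k)+\frac{ik}{\sqrt L}\sum_{p+q=k}\sum_{b,c}
T_{abc}u_b(p)u_c(q)+ik\,\eta_a(k).
\label{burgers}
\end{equation}
Because $T$ is totally symmetric, the non-linear term conserves $\sum|u|^2$ as
well as phase space volume. Solutions therefore exist for all time, and the
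Gaussian measure with $\langle|u_a(k)|^2\rangle=1$ is stationary
\cite{DMKB,FH,GP}. In this state let
$S_N(k,t)=\langle u_a(k,t)\bar u_a(k,0)\rangle$. It is independent of $a$, and
by reflection symmetry it is real and even in $k$. The MC equation for this
quantity is \cite{BKS}
\begin{gather}
\partial_tS(k,t)=-k^2S(k,t)-2k^2\int_0^tM(k,t-t')S(k,t')\,dt',\nonumber\\
M(k,t)=\int_pS(p,t)S(k-p,t),\qquad S(k,0)=1 .
\label{MC1}
\end{gather}
Let $K$ be the largest integer with $(2K-1)!!\,\epsilon\le1$, so that
$K\sim\ln N/(2\ln\ln N)$. Our second result is that Eq.~(\ref{MC1}) has a
unique solution for all time, and that for all $k$, $t\ge0$, $L$ and $\Lambda$
\begin{equation}
|S_N(k,t)-S(k,t)|\lesssim K(1+t)^{1/2}e^{-K\gamma(t)},\qquad
\gamma(t)=(1+384\,t)^{-1/3}.
\label{main2}
\end{equation}

We use the representation of the generator on Wick polynomials, as developed
for the Burgers equation by Gubinelli and Perkowski \cite{GP}. A polynomial of
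total momentum $k\in\cK$ is written
\begin{equation}
F=\sum_{n\ge1}\frac{L^{(1-n)/2}}{n!}\sum_{k_1+\cdots+k_n=k}
\psi_n(k_1,\ldots,k_n)\cdot{:}\,u(k_1)\otimes\cdots\otimes u(k_n)\,{:}\ ,
\end{equation}
where $\psi_n$ takes values in $V^{\otimes n}$ and is symmetric under
relabelling of the $n$ particles. Then
$\langle|F|^2\rangle=\|\psi\|^2=\sum_n\int^{(n)}|\psi_n|^2$, with
$\int^{(n)}=(L^{1-n}/n!)\sum_{k_1+\cdots+k_n=k}$. The generator is
$\cL=-\cH+\cA_++\cA_-$, where $\cH$ multiplies by $\sum_ik_i^2$ and
\begin{align}
\cA_+\psi_n&=2i\sum_{i<i'}(k_i+k_{i'})\,Y_{ii'}\,
\psi_n(k_i+k_{i'},\ldots),\nonumber\\
\cA_-\psi_{n+1}&=i\sum_{i}k_i\int_pY^*\psi_{n+1}(p,k_i-p,\ldots).
\label{gen}
\end{align}
The subscripts label particles, and the dots stand for those left unchanged.
The map $Y_{ii'}$ splits one particle into the pair $i,i'$, and $Y^*$ merges
the two displayed particles into particle $i$.

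To obtain Eq.~(\ref{gen}), write each $u$ in the non-linear term as a creation
operator plus an annihilation operator. Symmetrizing over the annihilation
operators replaces $k$ by $p/2$ in the terms with two of them, and by
$(k-p-q)/3=0$ in the term with three. We shall repeatedly use the counting
identity
\begin{equation}
\int^{(n+1)}\sum_{i<i'}=\frac12\int^{(n)}\sum_i\int_p ,
\label{count}
\end{equation}
in which a pair with total momentum in $\cK$ is regarded as a particle that has
been split. It shows that $\cA_-=-\cA_+^*$.

The time-reversed process thus has generator $-\cH-\cA_+-\cA_-$. Let $R_{t'}$
be a time-dependent polynomial of the above form. Applying It\^o's formula to
$\cH^{-1}R_{t'}$ forwards and backwards in time, and adding, expresses
$2\int R\,dt'$ as a sum of two martingales. This gives the standard estimate
\cite{GJ}
\begin{equation}
\Bigl\langle\Bigl|\int_0^tR_{t'}(u(t'))\,dt'\Bigr|^2\Bigr\rangle
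\le2\int_0^t\|R_{t'}\|_{-1}^2\,dt',\qquad
\|R\|_{-1}^2=\langle R,\cH^{-1}R\rangle .
\label{ito}
\end{equation}

We next construct the $N=\infty$ theory directly. Replace $V^{\otimes n}$ by a
space whose orthonormal basis consists of the $(2n-3)!!$ rooted binary trees
with $n$ labelled leaves. Call two leaves attached to the same vertex a cherry,
and let $Y$ replace a leaf by a cherry. This is again an isometry. Its adjoint
gives zero unless the two leaves to be merged form a cherry. With this $Y$,
Eq.~(\ref{gen}) defines $\cL$ on trees, and $\cA_-=-\cA_+^*$ still holds.

Let $\cN$ multiply $\psi_n$ by $n$. The cherries of a tree are disjoint, so for
$m\ge0$ and any tree-valued $\xi$
\begin{equation}
\sum_{i<i'}(k_i^2+k_{i'}^2+m^2)|Y_{ii'}^*\xi|^2
\le(\cH+\tfrac12m^2\cN)|\xi|^2 .
\end{equation}
Comparison with an integral, together with $p^2+(k-p)^2\ge(p^2+k^2)/3$, gives
\begin{equation}
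\int_p\frac1{p^2+(k-p)^2+m^2}\le\min\Bigl(\frac1{2m},\frac3{2|k|}\Bigr).
\label{loop}
\end{equation}
From the Schwarz inequality and Eq.~(\ref{count}) we then have
\begin{equation}
|\langle\xi,\cA_+\psi\rangle|^2\le
\bigl\langle\xi,(\cH+\tfrac12m^2\cN)\xi\bigr\rangle\,
\Bigl\langle\psi,\sum_i\min(k_i^2/m,\,3|k_i|)\,\psi\Bigr\rangle .
\label{form}
\end{equation}
The choices $m=0$ and $m=1$ show that on trees
\begin{equation}
\|\cA_\pm\psi\|_{-1}^2\lesssim\langle\psi,(\cH+\cN)\psi\rangle .
\label{minus}
\end{equation}

Consider $\partial_t\psi=\cL\psi$ on trees, starting from a single leaf of
momentum $k$ with amplitude one. At first truncate it at some maximum $n$, and
put $\xi=e^{\gamma(t)\cN}\psi$. Then
\begin{equation}
\tfrac12\partial_t\|\xi\|^2=\langle\xi,(\dot\gamma\cN-\cH)\xi\rangle
+2\sinh\gamma\;{\rm Re}\langle\xi,\cA_+\xi\rangle .
\end{equation}
By Eq.~(\ref{form}) with $m=16\sinh^2\gamma$, the last term is at most
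$\langle\xi,(\frac12\cH+64\sinh^4\!\gamma\;\cN)\xi\rangle$. Since $\gamma\le1$
we have $64\sinh^4\gamma\le128\gamma^4=-\dot\gamma$. Therefore
\begin{equation}
\sum_ne^{2n\gamma(t)}\Bigl[\|\psi_n(t)\|^2
+\int_0^t\langle\psi_n,\cH\psi_n\rangle\,dt'\Bigr]\le e^2 .
\label{tail}
\end{equation}
Each component and its time derivative are bounded independently of the
truncation. A subsequence therefore converges to a solution of the full
equation, which also satisfies Eq.~(\ref{tail}).

Solutions with bounded norm are unique. For if $\xi$ is the difference of two,
Eq.~(\ref{form}) gives
$\sum_{n'\le n}\|\xi_{n'}(t)\|^2\le c_\Lambda\,n\int_0^t\|\xi_n\|\,\|\xi_{n+1}\|\,dt'$.
The integrals are summable in $n$, so the right side tends to zero along a
subsequence. The same argument applies to the equations for $n\ge2$ alone, with
$\psi_1$ as a given source.

For a tree $\tau$ with momenta on its leaves, let $\psi(\tau,t)$ be its
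amplitude in the solution with the same total momentum. Let $S(k,t)$ be the
amplitude of the single leaf. If $\tau$ consists of $\tau_1$ and $\tau_2$
joined at the root, then
\begin{equation}
\psi(\tau,t)=2ik\int_0^tS(k,t')\,\psi(\tau_1,t-t')\,\psi(\tau_2,t-t')\,dt' .
\label{product}
\end{equation}
Indeed every leaf and every cherry of $\tau$ belongs to $\tau_1$ or to
$\tau_2$, so $\cL$ acts on the two subtrees separately. The only exception is
the tree with two leaves, which has the source $2ikS$. Both sides of
Eq.~(\ref{product}) thus solve the same equations for $n\ge2$, vanish at $t=0$
and have bounded norm on finite time intervals, and so they are equal.
Substituting the two-leaf case into the equation for $\psi_1$ gives exactly
Eq.~(\ref{MC1}). That equation therefore has a global solution, which is unique
because it is a finite Volterra system with a polynomial non-linearity.

To compare with finite $N$, fix a component $a$. Let $U$ send a tree to the
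tensor in $V^{\otimes n}$ obtained by putting $T$ at each vertex and the index
$a$ on the root. Then $|U\tau|=1$, and $U$ commutes with $Y$, $\cH$ and
$\cA_+$. Merging two leaves that are not a cherry produces a network with one
cycle, of length at least three. By Schur's lemma fixing the root index divides
its squared norm by $N$, so that
\begin{equation}
|Y_{ii'}^*U\tau|\le\epsilon\qquad\mbox{unless $i,i'$ is a cherry of $\tau$.}
\label{wrong}
\end{equation}
It follows that $|\langle U\tau,U\tau'\rangle|\le\epsilon$ for $\tau\ne\tau'$:
remove common cherries until one tree has a cherry that the other lacks, and
apply Eq.~(\ref{wrong}). For $n\le K+1$ there are at most $1/\epsilon$ trees.
On these spaces the operator norms therefore satisfy
\begin{equation}
\|U\|^2\le2,\qquad\|Y^*U-UY^*\|^2\le\epsilon .
\label{U}
\end{equation}

Let $\psi_{\le K}$ be the part of $\psi$ with $n\le K$, and let $F_{t'}$ be the
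polynomial with kernel $U\psi_{\le K}(t-t')$. Then $F_t=u_a(k)$, and the linear
part of $F_0$ is $S(k,t)u_a(k)$. It\^o's formula gives
\begin{equation}
S_N(k,t)-S(k,t)=\Bigl\langle\bar u_a(k,0)\int_0^tR_{t'}(u(t'))\,dt'\Bigr\rangle,
\end{equation}
where $R=(\partial_{t'}+\cL)F$ has the kernel
\begin{equation}
(\cA_-U-U\cA_-)\psi_{\le K}+U(\cA_+\psi_K-\cA_-\psi_{K+1}).
\end{equation}
By Eq.~(\ref{U}), the scalar product of the first term with any $\xi$ is at
most
$\epsilon^{1/2}\sum_{n<K}\int^{(n)}\sum_i|k_i||\xi_n|\int_p|\psi_{n+1}|$.
Apply the Schwarz inequality, Eq.~(\ref{loop}) with $m=1$, and
Eq.~(\ref{count}). The squared $\|\cdot\|_{-1}$ norm of this term is then at
most
\begin{equation}
\epsilon\sum_{n\le K}\int^{(n)}\sum_{i<i'}(k_i^2+k_{i'}^2+1)|\psi_n|^2
\le\epsilon K\langle\psi_{\le K},(\cH+\cN)\psi_{\le K}\rangle .
\end{equation}
The second term is controlled by Eqs.~(\ref{minus}) and (\ref{U}). Using
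Eq.~(\ref{tail}) in both,
\begin{equation}
\int_0^t\|R\|_{-1}^2\,dt'\lesssim K^2(1+t)\bigl(\epsilon+e^{-2K\gamma(t)}\bigr).
\end{equation}
Since $\epsilon\le1/(2K-1)!!\lesssim e^{-2K}$, Eq.~(\ref{ito}) yields
Eq.~(\ref{main2}).

Finally we determine the exponent. With heights measured from their spatial
mean, the growth of fluctuations in the stationary state is described by
\begin{equation}
W_N^2(t)=\langle[\phi_a(x,t)-\phi_a(x,0)]^2\rangle
=2\int_k\frac{1-S_N(k,t)}{k^2},
\end{equation}
which should behave as $t^{2\chi/z}$. The Gaussian measure fixes $\chi=1/2$.
The value $z=3/2$ is usually inferred from $\chi+z=2$, but for $j>0$ there is
no Galilean invariance to enforce this relation, and for Eq.~(\ref{MC1}) it
comes from assuming a scaling solution. The exponent has been proved for the
scalar equation \cite{BQS}. For coupled equations it has been seen in
simulations \cite{coupled}, while rigorous resolvent estimates of the type
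introduced in Ref.~\cite{LQSY} do not reach it in $d=1$. Our third result is
\begin{equation}
\mu^{-2/3}\lesssim\mu\int_0^\infty e^{-\mu t}W_N^2(t)\,dt
\lesssim\mu^{-2/3}\bigl(\ln\mu^{-1}\bigr)^{2/3},
\label{main3}
\end{equation}
for $0<\mu\le\frac12$, $L\ge5\mu^{-2/3}$ and $\Lambda\ge12$. For $N=\infty$,
where $S$ replaces $S_N$, it holds for all such $\mu$. In this time-averaged
sense $\chi/z=1/3$ and $z=3/2$. For any $\zeta>0$ and $N\ge N_0(\zeta)$ it
holds for all $\mu\ge(\ln N)^{-3+\zeta}$.

Take first $N=\infty$. By Eq.~(\ref{main2}), $S(k,|t|)$ is a limit of real
autocorrelation functions. It is thus the Fourier transform of a symmetric
probability measure $\rho_k=\rho_{-k}$. Let $h(k,\omega)$ and $m(k,\omega)$ be
the real parts of the Laplace transforms $\hat S$ and $\hat M$ at
$\mu+i\omega$. With $P_\mu(\omega)=\mu/(\mu^2+\omega^2)$ we have
\begin{equation}
h=P_\mu*\rho_k,\qquad m=\int_pP_\mu*\rho_p*\rho_{k-p},\qquad\int h\,d\omega=\pi .
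\end{equation}
Put $f(k)=\mu h(k,0)$, so that $0\le f\le1$. The quantity to be bounded is
$w=2\int_k(1-f)/k^2$. Equation (\ref{MC1}) reads
$\hat S^{-1}=\mu+i\omega+k^2(1+2\hat M)$, which implies
\begin{equation}
h\le\frac1{\mu+k^2(1+2m)},\qquad
\frac{1-f(k)}{k^2}=\frac{f(k)[1+2m(k,0)]}{\mu}.
\label{laplace}
\end{equation}
The inequality $1+(x-y)^2\le2(1+x^2)(1+y^2)$ shows that
$P_\mu*\rho_p\ge\frac12f(p)P_\mu$. Inserting this in $m$ gives
\begin{equation}
k^2\,h(k,\omega)\int_pf(p)\,h(k-p,\omega)\le1 .
\label{key}
\end{equation}
Both halves of Eq.~(\ref{main3}) follow from this inequality.

For the lower bound put $\delta=3\mu^{2/3}$. Call $k\in\cK$ bad if
$0<k\le4\delta$ and $f(k)<\frac12$. By the conditions on $L$ and $\Lambda$,
each of the intervals $[\delta,2\delta]$ and $[3\delta,4\delta]$ has
$\int_k$-measure at least $\delta/4\pi$. Suppose that the bad set has measure
at most $\delta/16\pi$. Then some $k\in[3\delta,4\delta]$ is not bad, and the
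$p\in[\delta,2\delta]$ for which neither $p$ nor $k-p$ is bad have measure at
least $\delta/8\pi$. At $\omega=0$ the left side of Eq.~(\ref{key}) is then at
least $9\delta^3/(64\pi\mu^2)=243/(64\pi)>1$, a contradiction. The bad set thus
has measure greater than $\delta/16\pi$, and so $w\ge1/(256\pi\delta)$.

For the upper bound let $\delta>0$ be arbitrary, and define
$g(k,\omega)=\int_{|p|\le\delta}f(p)h(k-p,\omega)$, so that
$\int g\,d\omega\le\delta$. Since $P_\mu*P_\mu=\pi P_{2\mu}\ge\frac\pi2P_\mu$,
we have $m(p,0)\le\frac2\pi\int_k\int h(k,\omega)h(k-p,\omega)\,d\omega$. Using
the identity in Eq.~(\ref{laplace}) for momenta below $\delta$, and $1-f\le1$
above it,
\begin{equation}
w\lesssim\frac1\delta+\frac\delta\mu+\frac1\mu\int_k\int hg\,d\omega .
\end{equation}
Equation (\ref{key}) gives $hg\le\sqrt{hg}/|k|$, and Eq.~(\ref{laplace}) gives
$h\le1/(\mu+k^2)$. With the Schwarz inequality these yield
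\begin{equation}
\int hg\,d\omega\le\min\Bigl(\frac{\sqrt{\pi\delta}}{|k|},
\frac{\delta}{\mu+k^2}\Bigr).
\end{equation}
Use the first bound for $\mu<|k|\le1$ and the second elsewhere. Then
$w\lesssim\delta^{-1}+\mu^{-1}(\delta+\delta^{1/2}\ln\mu^{-1})$, and the choice
$\delta=(\mu/\ln\mu^{-1})^{2/3}$ proves Eq.~(\ref{main3}) for $N=\infty$.

To pass to finite $N$ we need a crude bound at small $k$. Integrate
Eq.~(\ref{burgers}) in time for $|k|\le1$. The part of the non-linear term with
$\min(|p|,|q|)\le1$ has norm $O(|k|)$, and the remainder has $\|\cdot\|_{-1}$
norm $O(|k|)$. By stationarity and Eq.~(\ref{ito}),
$1-S_N\lesssim k^2(1+t)^2$, and the same bound follows for $S$. Hence $W_N^2$
and $W_\infty^2$ are $O((1+t)^2)$, and for every $\delta>0$
\begin{equation}
|W_N^2-W_\infty^2|\lesssim\delta(1+t)^2+\delta^{-1}\max_k|S_N-S| .
\end{equation}
Take $\delta^2$ equal to the bound in Eq.~(\ref{main2}). For
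$t\le(\ln N)^{3-\zeta/2}$ the difference is then smaller than any power of
$1/\ln N$. Later times are negligible in Eq.~(\ref{main3}), because there
$\mu t\ge(\ln N)^{\zeta/2}$. The two Laplace transforms differ by $o(1)$
uniformly in $\mu$, $L$ and $\Lambda$, which completes the proof.

Several questions remain. For $d>1$ our result, Eq.~(\ref{dyson}), holds order
by order only, and we have not determined $z$ or the upper critical dimension.
The non-perturbative argument relies on the Gaussian stationary state, which is
special to $d=1$. In that dimension we expect the logarithm in
Eq.~(\ref{main3}) to be an artifact of the proof, and the limit $t\to\infty$ at
fixed $N$ is still open. It would be interesting to evaluate $\Sigma_2$ on the
scaling solutions of Refs.~\cite{colaiori,canet}. Equation (\ref{dyson})
suggests that for $d>1$ the exponent approaches its mode coupling value with an
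oscillating correction proportional to $\kappa$, so that it need not vary
monotonically with $j$.

\begin{thebibliography}{99}
\bibitem{KPZ} M. Kardar, G. Parisi, and Y.-C. Zhang, Phys. Rev. Lett. {\bf 56},
889 (1986).
\bibitem{BKS} H. van Beijeren, R. Kutner, and H. Spohn, Phys. Rev. Lett.
{\bf 54}, 2026 (1985).
\bibitem{cates} J. P. Bouchaud and M. E. Cates, Phys. Rev. E {\bf 47}, R1455
(1993); E. Frey, U. C. T\"auber, and T. Hwa, Phys. Rev. E {\bf 53}, 4424
(1996).
\bibitem{DMKB} J. P. Doherty, M. A. Moore, J. M. Kim, and A. J. Bray, Phys.
Rev. Lett. {\bf 72}, 2041 (1994). We refer to the text of
arXiv:cond-mat/9307053.
\bibitem{colaiori} M. A. Moore et al., Phys. Rev. Lett. {\bf 74}, 4257 (1995);
F. Colaiori and M. A. Moore, Phys. Rev. Lett. {\bf 86}, 3946 (2001).
\bibitem{canet} L. Canet and M. A. Moore, Phys. Rev. Lett. {\bf 98}, 200602
(2007).
\bibitem{kraichnan} R. H. Kraichnan, J. Math. Phys. {\bf 2}, 124 (1961).
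\bibitem{BDG} G. Ben Arous, A. Dembo, and A. Guionnet, Probab. Theory Relat.
Fields {\bf 136}, 619 (2006).
\bibitem{mou} C.-Y. Mou and P. B. Weichman, Phys. Rev. Lett. {\bf 70}, 1101
(1993).
\bibitem{amit} D. J. Amit and D. V. I. Roginsky, J. Phys. A {\bf 12}, 689
(1979).
\bibitem{BD} D. Benedetti and N. Delporte, arXiv:2012.12238. The conjecture is
their Eq.~(2.10). In our notation it asserts that irreducible non-melonic
graphs have $|A|\lesssim N^{-\alpha}$ for some $\alpha>0$.
\bibitem{BLM} A. Biggs, L. L. Lin, and J. Maldacena, arXiv:2601.08908.
\bibitem{norm} Ref.~\cite{DMKB} displays an additional factor $N^{-1/2}$ in the
coupling. With the orthogonality relation (\ref{orth}), it is the normalization
of Eq.~(\ref{model}) that leads to the MC equations given there.
\bibitem{roberts} G. Ponzano and T. Regge, in {\it Spectroscopic and Group
Theoretical Methods in Physics} (North-Holland, Amsterdam, 1968); J. Roberts,
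Geom. Topol. {\bf 3}, 21 (1999).
\bibitem{edmonds} A. R. Edmonds, {\it Angular Momentum in Quantum Mechanics}
(Princeton University Press, 1957), Chap.~7. Graphs given by a single sum over
$6j$ symbols are the ones treated analytically in Ref.~\cite{amit}.
\bibitem{LEC} A. Lempel, S. Even, and I. Cederbaum, in {\it Theory of Graphs},
P. Rosenstiehl ed. (Gordon and Breach, New York, 1967), p.~215.
\bibitem{MS} J. A. Mingo and R. Speicher, J. Funct. Anal. {\bf 262}, 2272
(2012).
\bibitem{SG} K. Schulten and R. G. Gordon, J. Math. Phys. {\bf 16}, 1961
(1975). Their semiclassical solution of the recursion is in {\bf 16}, 1971
(1975).
\bibitem{GK} S. W. Graham and G. Kolesnik, {\it Van der Corput's Method of
Exponential Sums} (Cambridge University Press, 1991), Theorem 2.1.
\bibitem{MSR} P. C. Martin, E. D. Siggia, and H. A. Rose, Phys. Rev. A {\bf 8},
423 (1973).
\bibitem{cube} The logarithm for the cube, with constants guessed numerically,
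appears in S. Garoufalidis and R. van der Veen, with an appendix by D. Zagier,
Geom. Topol. {\bf 17}, 1 (2013). See also Ref.~\cite{BLM}.
\bibitem{FH} T. Funaki and M. Hoshino, J. Funct. Anal. {\bf 273}, 1165 (2017).
\bibitem{GP} M. Gubinelli and N. Perkowski, Probab. Theory Relat. Fields
{\bf 178}, 1067 (2020). Energy estimates weighted by particle number are also
taken from this work.
\bibitem{GJ} M. Gubinelli and M. Jara, Stoch. PDE: Anal. Comp. {\bf 1}, 325
(2013).
\bibitem{BQS} M. Bal\'azs, J. Quastel, and T. Sepp\"al\"ainen, J. Amer. Math.
Soc. {\bf 24}, 683 (2011).
\bibitem{coupled} D. Roy, A. Dhar, K. Khanin, M. Kulkarni, and H. Spohn, J.
Stat. Mech. 033209 (2024); J. Schmidt, \v{Z}. Krajnik, and V. Popkov,
arXiv:2601.04116. On the status of mode coupling for such systems see M.
Koterle and E. Ilievski, arXiv:2607.22527.
\bibitem{LQSY} C. Landim, J. Quastel, M. Salmhofer, and H.-T. Yau, Commun.
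Math. Phys. {\bf 244}, 455 (2004).
\end{thebibliography}
\end{document}
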